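\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[a4paper,body={160mm,230mm},centering]{geometry}

\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{hyp}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{\bf Krylov--Safonov estimates and quasilinear quadratic PDEs in Hilbert spaces}
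\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Krylov's estimate and the Krylov--Safonov H\"older estimate for It\^o processes in a Hilbert space, driven by a cylindrical Wiener process. No continuity of the diffusion coefficient is assumed. The covariance is uniformly elliptic and stays within a bounded, arbitrarily large, Hilbert--Schmidt distance of the identity. The constants do not depend on the dimension, and no weaker Schatten norm is sufficient for this. As an application we solve, on any time interval, quadratic forward-backward systems whose diffusion coefficient depends on the backward component, and the associated quasilinear Kolmogorov equations.
\end{abstract}

\section{Introduction}

We study the forward-backward system
\begin{equation}\label{fb}
\left\{\begin{array}{ll}
dX_r=\big(AX_r+b(r,X_r,Y_r,Z_r)\big)\,dr+\sigma(r,X_r,Y_r)\,dW_r,\quad & X_t=x,\\[.3em]
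dY_r=-F(r,X_r,Y_r,Z_r)\,dr+Z_r\,dW_r, & Y_T=\Phi(X_T).
\end{array}\right.
\end{equation}
Here $X$ lives in a Hilbert space $H$, the operator $A$ is self-adjoint, $W$ is a cylindrical Wiener process, and $F$ may grow quadratically in $z$. When $b=0$, the function $u(t,x)=Y_t$ should solve
\begin{equation}\label{pde}
\partial_tu+\tfrac12\Tr\big[\sigma\sigma^*(t,x,u)\nabla^2u\big]+\la Ax,\nabla u\ra+F\big(t,x,u,\nabla u\,\sigma(t,x,u)\big)=0,\qquad u(T,\cdot)=\Phi .
\end{equation}

If $\sigma$ does not depend on $y$, this equation is semilinear. Fuhrman and Tessitore \cite{FT} solved it in the mild sense for Lipschitz generators. Briand and Confortola \cite{BC} treated quadratic generators by means of BMO martingales, and Masiero \cite{Ma} weakened the regularity of the data when the noise is additive and nondegenerate. The quasilinear problem is well understood in finite dimension: see Ladyzhenskaya, Solonnikov and Ural'tseva \cite{LSU}, Ma, Protter and Yong \cite{MPY}, Delarue \cite{De} and Jackson \cite{Ja}. In Hilbert spaces, Guatteri \cite{Gu} solved coupled systems in small time, and globally for particular systems arising in control.

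The obstruction to a global theory is the following. The coefficient $\sigma(t,x,u(t,x))$ is no more regular than $u$, so one needs a modulus of continuity for $u$ which uses no regularity of the diffusion coefficient. In $\R^d$ it is provided by the theorem of Krylov and Safonov \cite{KS}. Its proofs rest on Krylov's $L^{d+1}$ estimate \cite{Kr}, or its elliptic counterpart, and on a covering argument (see \cite{Mo} for a short one). Both degenerate as $d\to\infty$.

The results we know in infinite dimension require some continuity of $\sigma$. It is Lipschitz in \cite{PZ} and H\"older in \cite{CD,Za,ABGP,Han}. The recent work on irregular drifts \cite{DFPR,ABGS} concerns constant $\sigma$. Coupling gives dimension-free bounds when the local oscillation of $\sigma$ is small in Hilbert--Schmidt norm \cite{PW}. On the negative side, the usual Harnack inequality fails even for Ornstein--Uhlenbeck operators \cite{BG}.

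An example shows that ellipticity alone cannot be enough, and points to the right hypothesis. On $[0,1]\times\R^d$ put
$$
\ep=\frac{\log d}{\sqrt d},\qquad w=|x|^2-d(1+t),\qquad u=\arctan(\ep w),\qquad k=-\frac{4\ep^2|x|^2w}{d(1+\ep^2w^2)} .
$$
Differentiating gives $\frac12\Tr\nabla^2u=-(1+k)\partial_tu$. Since $|x|^2\le|w|+2d$, we have $|k|\le 4/d+4\ep$. So for large $d$,
\begin{equation}\label{example}
\partial_tu+\tfrac12\Tr[a\nabla^2u]=0,\qquad a=(1+k)^{-1}I .
\end{equation}
As $d\to\infty$, the matrix $a-I$ tends uniformly to $0$ in operator norm, and in every Schatten norm of index $q>2$. Yet $|u|\le\pi/2$, and $u(0,\cdot)$ increases by at least $\pi/4$ between the spheres of radii $\sqrt d$ and $\sqrt d+1/(2\log d)$. The Hilbert--Schmidt norm of $a-I$ is of order $\log d$.

We prove that a Hilbert--Schmidt bound is all that is needed. Suppose that $a=\sigma\sigma^*$ is merely predictable, uniformly elliptic, and that $a-I$ is bounded in Hilbert--Schmidt norm. Let $\nu$ be the occupation measure of the process, and $\mu$ that of the Ornstein--Uhlenbeck process. Theorem~\ref{main} states that
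$$
\big(\mu(\Gamma)/2\big)^p\le\nu(\Gamma)\le2\,\mu(\Gamma)^{1/p}\qquad\text{for every Borel set }\Gamma ,
$$
with an explicit $p$ which depends neither on the dimension nor on $A$. The upper bound is Krylov's estimate and the lower bound is the Krylov--Safonov estimate. H\"older regularity follows (Theorem~\ref{holder}), even with a BMO drift, which is what a quadratic generator produces. To our knowledge these are the first estimates of this kind in infinite dimension. In $\R^d$ the hypothesis is just uniform ellipticity, so the classical whole-space estimates are included.

The proof has two ingredients. The first is the method of sliding paraboloids of Cabr\'e \cite{Ca} and Savin \cite{Sa}, used with a weighted measure as in Wang and Zhang \cite{WZ}. We move the paraboloids along the Gaussian flow. The Jacobian is then controlled by a Carleman--Fredholm determinant, as in optimal transport on Wiener space \cite{FU}. The second is an obstacle problem, which takes the place of the covering argument. Obstacle problems were combined with the Aleksandrov estimate, for another purpose, in \cite{CSW}. Viewing the Green function as a Muckenhoupt weight is due to Fabes and Stroock \cite{FS}, and the final self-improvement is in the spirit of Gehring \cite{Ge}.

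Section~\ref{sec2} fixes the notations. Section~\ref{sec3} proves the estimates for It\^o processes. In Section~\ref{sec4} we solve \eqref{fb} on an arbitrary interval, and Section~\ref{sec5} deals with Kolmogorov equations.

\section{Notations}\label{sec2}

\subsection{Vector spaces and stochastic processes}

$H$ and $\Xi$ are real separable Hilbert spaces, possibly of finite dimension, and $T>0$ is fixed. We write $|\cdot|_2$ for the Hilbert--Schmidt norm and $L_2$ for spaces of Hilbert--Schmidt operators. Measurability of operator-valued maps is meant in the strong sense. $W$ is a cylindrical Wiener process in $\Xi$ with respect to a filtration $(\cF_r)$, and $\E_r$ is the conditional expectation given $\cF_r$. Evolution equations are understood in the mild sense \cite{DZ}.

For probability measures we set $\|n-n'\|=\sup_\Gamma|n(\Gamma)-n'(\Gamma)|$. We denote by $\cW(n,n')$ the Wasserstein distance of order one, and by $\Ent(n|n')$ the relative entropy.

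\begin{hyp}\label{hA}
$A$ is self-adjoint, and $Ae_k=-\lambda_ke_k$ for an orthonormal basis $(e_k)$ of $H$ and numbers $\lambda_k\ge0$. For some $\gamma<1/2$, the function $r^\gamma|e^{rA}|_2$ is bounded on $(0,T]$.
\end{hyp}

This assumption is in force throughout. Let $Q_r=\int_0^re^{2vA}dv$, and let $\cN_r^x$ be the Gaussian measure with mean $e^{rA}x$ and covariance $Q_r$. Checking on each $e_k$, we find
\begin{equation}\label{M}
M_r:=e^{2rA}Q_r^{-1}=Q_r^{-1}+2A,\qquad 0\le M_r\le Q_r^{-1},\qquad M_r\le r^{-1}I,\qquad Q_r\le rI .
\end{equation}
The Cameron--Martin formula and Pinsker's inequality then give
\begin{equation}\label{gausstv}
\|\cN_r^x-\cN_r^y\|\le|x-y|/(2\sqrt r).
\end{equation}

\subsection{The class $\cA_\Delta$}

Let $\varphi(z)=z-1-\log z$ for $z>0$. This function is convex and nonnegative.

\begin{df}
For $\Delta\ge0$, $\cA_\Delta$ is the set of bounded, positive, invertible operators $a$ on $H$ such that $\Tr\varphi(a)\le\Delta$.
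\end{df}

We have $(\sqrt z-1)^2\le\varphi(z)\le(z-1)^2/z$ and $\varphi(z)\ge-1-\log z$. Hence every $a\in\cA_\Delta$ satisfies
\begin{equation}\label{facts}
a\ge e^{-1-\Delta}I,\qquad|\sqrt a-I|_2^2\le\Delta .
\end{equation}
Conversely, if $a\ge\lambda I$ and $|a-I|_2\le M$, then $a\in\cA_{M^2/\lambda}$.

In $\R^d$ we have $\Tr\varphi(a)=\Tr a-d-\log\det a$, so $\cA_\Delta$ is compact and convex. The compression of $a\in\cA_\Delta$ to a finite-dimensional subspace is again in $\cA_\Delta$. Indeed, for an eigenbasis $(f_i)$ of the compression, Jensen's inequality gives $\sum\varphi(\la af_i,f_i\ra)\le\sum\la\varphi(a)f_i,f_i\ra\le\Delta$.

\begin{df}
A \emph{$(\Delta,N)$-process from $(t,x)$} is a process, on any stochastic basis, of the form
$$
X_r=e^{(r-t)A}x+\int_t^re^{(r-v)A}\sigma_v\,(\theta_v\,dv+dW_v),\qquad t\le r\le T .
$$
Here $\sigma$ and $\theta$ are predictable, with values in $L(\Xi,H)$ and $\Xi$. We require that $a_v:=\sigma_v\sigma_v^*\in\cA_\Delta$, and that $\E_\tau\int_\tau^T|\theta_v|^2dv\le N^2$ for every stopping time $\tau\in[t,T]$.
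\end{df}

The process $\bar W=\int a^{-1/2}\sigma\,dW$ is a cylindrical Wiener process in $H$, and $\sigma\,dW=d\bar W+(\sqrt a-I)\,d\bar W$. Therefore, by \eqref{facts},
\begin{equation}\label{W1}
\cW\big(\mathrm{Law}(X_r),\cN^x_{r-t}\big)\le K\sqrt{r-t},\qquad K:=\sqrt\Delta+(1+\sqrt\Delta)N .
\end{equation}

\section{It\^o processes with measurable coefficients}\label{sec3}

Given a process $X$ from $(t,x)$ and $0<\ell\le T-t$, we define two probability measures on $[0,1]\times H$:
\begin{equation}\label{occ}
\nu(ds,dz)=ds\,\p(X_{t+\ell s^2}\in dz),\qquad\mu(ds,dz)=ds\,\cN^x_{\ell s^2}(dz).
\end{equation}
Our aim is to compare them. We begin with a smooth diffusion in $\R^d$, for $t=0$, $\ell=1$ and $x=0$. This setting is kept until the end of Proposition~\ref{smooth}.

Call a function on $[0,1]\times\R^d$ \emph{regular} if it is bounded and continuous, together with its derivatives of all orders in the space variable. Fix a regular $a$ with values in $\cA_\Delta$. In the time variable $s$ of \eqref{occ}, the diffusion and its space-time generator are
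$$
d\xi_s=2sA\xi_s\,ds+\sqrt{2s\,a(s,\xi_s)}\,dB_s,\qquad
\cL v=\partial_sv+s\Tr[a\nabla^2v]+2s\la Ax,\nabla v\ra ,
$$
where $B$ is a Brownian motion. Thus $\nu=ds\,\p(\xi_s\in dz)$ with $\xi_0=0$.

Call $v\in C^{1,2}([0,1]\times\R^d)$ a \emph{test function} if $v(1,\cdot)=0$ and $v,\nabla v,\nabla^2v,\cL v$ are bounded. It\^o's formula then gives $v(0,0)=-\nu(\cL v)$. We use the following classical fact (see \cite{PP}). If $f$ is regular and $\beta\in C_b^\infty(\R)$, then the equation $\cL v=\beta(v)-f$ is solved by a test function.

Put $R_s=Q_{s^2}^{1/2}$ and $\bar\mu=ds\otimes\cN(0,I)$. The measure $\mu$ is the image of $\bar\mu$ under $(s,\eta)\mapsto(s,R_s\eta)$. The first lemma is a dimension-free Aleksandrov estimate.

\begin{lemme}\label{abp}
Let $V$ be a test function, and for $s>0$ let
$$
g(s,\eta)=\min_{x\in\R^d}\Big\{V(s,x)+\frac{|x-R_s\eta|^2}{2s}\Big\}.
$$
Then $-V(0,0)\le\Delta+\log\mu(e^{\cL V})$. Moreover, for every interval $J$,
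\begin{equation}\label{abp2}
\bar\mu(g\in J)+\int_{V(0,0)}^0\ind_J(z)\,dz\le e^\Delta\int\ind_J\Big(V+\frac s2|\nabla V|^2\Big)\,e^{\cL V}d\mu ,
\end{equation}
where the integral on the left is oriented.
\end{lemme}

\begin{proof}
Write $Q=Q_{s^2}$ and $M=M_{s^2}$, so that $\frac d{ds}R_s=sMR_s$. Let $x$ be a minimizer for $(s,\eta)$, and put $q=\nabla V(s,x)$. Then
\begin{equation}\label{contact}
R_s\eta=x+sq,\qquad I+s\nabla^2V(s,x)\ge0,\qquad g(s,\eta)=V(s,x)+\frac s2|q|^2 .
\end{equation}

Substitute $x=R_s\zeta$ in the definition of $g$. Locally in $s$, the function $g(\cdot,\eta)$ is then a minimum, over $\zeta$ in a compact set, of functions of class $C^1$ in $(s,\zeta)$. So it is locally Lipschitz. Wherever it is differentiable, its derivative is obtained by differentiating at fixed $\zeta$, at any minimizer. This gives $\partial_sg(s,\eta)=G(s,x)$, where
$$
G(s,x):=\partial_sV+s\la Mx,q\ra+s^2\la Mq,q\ra-\tfrac12|q|^2 .
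$$
By \eqref{M} and \eqref{contact}, $|x|\le s(|\eta|+\|\nabla V\|_\infty)$, and hence $|\partial_sg|\le C(1+|\eta|)$. Also $g(0+,\eta)=V(0,0)$ and $g(1,\eta)=0$.

Now fix $s$. Let $n$ be the density of $\cN(0,Q)$, let $S(x)=x+s\nabla V(s,x)$, and let $D=\{x:\nabla S(x)\ge0\}$. For $x\in D$, apply the inequality $\log z\le z-1$ to the eigenvalues of $a^{1/2}\,\nabla S\,a^{1/2}$. We get
$$
\log\det\nabla S\le\Tr[a\nabla S]-d-\log\det a\le\Delta+s\Tr[a\nabla^2V].
$$
On the other hand,
$$
\log\frac{n(S(x))}{n(x)}=-s\la Q^{-1}x,q\ra-\frac{s^2}2\la Q^{-1}q,q\ra .
$$
We add these two relations to $G$. By \eqref{M} we have $M-Q^{-1}=2A$ and $s^2M\le\frac12s^2Q^{-1}+\frac12I$. The terms quadratic in $q$ therefore have a nonpositive sum, and
\begin{equation}\label{jac}
e^{G(s,x)}\,n(S(x))\det\nabla S(x)\le e^{\Delta+\cL V(s,x)}\,n(x),\qquad x\in D .
\end{equation}
By \eqref{contact}, every point $R_s\eta$ is the image under $S$ of a minimizer, which lies in $D$. The area formula, \eqref{jac} and an integration in $s$ give
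\begin{equation}\label{area}
\int\ind_J(g)\,e^{\partial_sg}\,d\bar\mu\le e^\Delta\int\ind_J\Big(V+\frac s2|\nabla V|^2\Big)\,e^{\cL V}d\mu .
\end{equation}
Finally, $\int_0^1\ind_J(g)\,\partial_sg\,ds=\int_{V(0,0)}^0\ind_J(z)\,dz$ for each $\eta$. The first claim follows from \eqref{area} with $J=\R$ and Jensen's inequality. The second follows from $e^z\ge1+z$.
\end{proof}

Choosing $V$ with $\cL V=f$, we obtain for every regular $f$
\begin{equation}\label{ent}
\nu(f)\le\Delta+\log\mu(e^f).
\end{equation}
This extends to bounded Borel $f$ by approximation $(\mu+\nu)$-almost everywhere. In particular $\nu$ has a density $\rho$ with respect to $\mu$.

The next lemma replaces the covering argument. The set $O$ plays the role of the union of the cubes in a Calder\'on--Zygmund decomposition of $f$ at height $1$.

\begin{lemme}\label{obstacle}
For every regular $f\ge0$ there are an open set $O\subset(0,1)\times\R^d$ and a number $c\ge0$ such that $f\le1$ almost everywhere outside $O$, and
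\begin{align}
\nu(O)+c&=\nu(f\ind_O),\label{oa}\\
\mu(O)-c&\le e^\Delta\int_Oe^{1-f}d\mu,\label{ob}\\
\mu(O)+kc&\le e^\Delta\int_Oe^{k(f-1)}d\mu\qquad\text{for all }k>0.\label{oc}
\end{align}
\end{lemme}

\begin{proof}
Let $\beta_\delta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\delta,\infty)$. Let $v_\delta$ be the test function which solves $\cL v_\delta=\beta_\delta(v_\delta)-f$. By comparison, $0\le v_\delta\le\|f\|_\infty$.

Since $\cL v_\delta$ is bounded uniformly in $\delta$, the interior parabolic estimates \cite[Chapter IV]{LSU} bound $v_\delta$ in $W^{2,1}_{q,\mathrm{loc}}((0,1)\times\R^d)$ for every finite $q$. These bounds depend on $d$ and on $a$, but they serve only for compactness. Along a sequence $\delta\to0$, we obtain $v_\delta\to v$ and $\nabla v_\delta\to\nabla v$ locally uniformly, $\cL v_\delta\to\cL v$ weakly$^*$ in $L^\infty$, and $v_\delta(0,0)\to c\ge0$.

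Put $O=\{v>0\}$. On $O$ we have $\beta_\delta(v_\delta)\to1$, so $\cL v=1-f$. Outside $O$ we have $\nabla v=0$, because $v\ge0$. Also $\cL v=0$ almost everywhere outside $O$, because the derivatives of a Sobolev function vanish almost everywhere on its level sets. As $\cL v+f\le1$, we get $f\le1$ almost everywhere outside $O$. Passing to the limit in $v_\delta(0,0)=-\int\rho\,\cL v_\delta\,d\mu$ gives \eqref{oa}.

Next apply \eqref{abp2} to $V=v_\delta$ and $J=(h,\infty)$, with $h>0$. Writing $g_\delta$ for the corresponding minimum, we have
$$
\bar\mu(g_\delta>h)-v_\delta(0,0)\le e^\Delta\int\ind_{\{v_\delta+\frac s2|\nabla v_\delta|^2>h\}}\,e^{1-f}d\mu .
$$
Outside $O$ the indicator tends to $0$. If $(s,R_s\eta)\in O$, then $\liminf g_\delta(s,\eta)>0$, because $v_\delta\ge0$ and $v_\delta\to v$ locally uniformly. Letting $\delta\to0$ and then $h\to0$ gives \eqref{ob}.

Finally apply \eqref{abp2} to $V=-kv_\delta$ and $J=(-\infty,-h)$, with $k\delta<h$. We have $g(s,\eta)\le V(s,R_s\eta)$. On the set where $V+\frac s2|\nabla V|^2<-h$, we have $kv_\delta>h$, and so $\cL V=k(f-1)$. Hence
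$$
\mu(kv_\delta>h)+kv_\delta(0,0)-h\le e^\Delta\int\ind_{\{kv_\delta>h\}}\,e^{k(f-1)}d\mu .
$$
The same two limits give \eqref{oc}.
\end{proof}

\begin{prop}\label{smooth}
Let $p=1+2e^{2\Delta+2}$. For every Borel function $f$ with $0\le f\le1$,
\begin{equation}\label{two}
\nu(f)\ge\big(\mu(f)/2\big)^p,\qquad\mu(f)\ge\big(\nu(f)/2\big)^p .
\end{equation}
\end{prop}

\begin{proof}
Put $k=\Delta+1$, so that $p-1=2e^{2k}$.

\emph{(a) Small values of $\rho$.} Let $0<r\le1$, and let $f\ge0$ be regular. By \eqref{ob} and \eqref{oa},
$$
\mu(f>1)\le\mu(O)\le c+e^k\int_Oe^{-f}d\mu\le\frac{e^k}r\big(c+\nu(O)\big)+e^k\int\Big(e^{-f}-\frac\rho r\Big)^+d\mu ,
$$
and $c+\nu(O)\le\nu(f)$. The resulting inequality,
$$
\mu(f>1)\le\frac{e^k}r\,\nu(f)+e^k\int\Big(e^{-f}-\frac\rho r\Big)^+d\mu ,
$$
extends to bounded Borel $f\ge0$ by approximation and Fatou's lemma. Take $E=\{\rho<r\}$ and $f=(k+1)\ind_E$. The last integrand vanishes outside $E$, so the last term is at most $\mu(E)/2$. Thus
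$$
r\mu(E)\le2e^k(k+1)\,\nu(E)\le(p-1)\,\nu(E).
$$
The convex function $G_-(r)=\int(r-\rho)^+d\mu$ equals $r\mu(E)-\nu(E)$, and its derivative is $\mu(E)$ almost everywhere. Hence $G_-\le(1-\frac1{p-1})\,rG_-'$, which implies $rG_-'\ge\frac p{p-1}G_-$. Since $G_-(1)\le1$, it follows that $G_-(r)\le r^{p/(p-1)}$.

For $0\le f\le1$ we deduce $\nu(f)\ge r\mu(f)-r^{p/(p-1)}$. The choice $r=(\mu(f)/2)^{p-1}$ gives the first inequality.

\emph{(b) Large values of $\rho$.} Let $r\ge1$, let $G_+(r)=\int(\rho-r)^+d\mu$, and let $f\ge0$ be regular. By \eqref{oc},
$$
\mu(O)+c\le e^{-1}\int_Oe^{kf}d\mu\le\tfrac12\mu(O)+\tfrac12\mu(e^{kf}-1).
$$
So $\mu(O)+c\le\mu(e^{kf}-1)$. Since $\nu(O)\le r\mu(O)+G_+(r)$, identity \eqref{oa} yields
$$
\nu\big(f\ind_{\{f>1\}}\big)\le\nu(O)+c\le r\mu(e^{kf}-1)+G_+(r).
$$
Again the inequality between the extreme terms extends to bounded Borel $f\ge0$. Take $E=\{\rho>r\}$ and $f=2\cdot\ind_E$. As $G_+(r)\le\nu(E)$, we get
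$$
G_+(r)\le\nu(E)\le e^{2k}r\mu(E)\le-(p-1)\,rG_+'(r)
$$
for almost every $r$. Hence $G_+(r)\le r^{-1/(p-1)}$.

For $0\le f\le1$ we deduce $\nu(f)\le r\mu(f)+r^{-1/(p-1)}$. If $\mu(f)>0$, the choice $r=\mu(f)^{-(p-1)/p}$ gives $\nu(f)\le2\mu(f)^{1/p}$. If $\mu(f)=0$, then $\nu(f)=0$.
\end{proof}

We can now remove the smoothness, the Markov property and the restriction on the dimension.

\begin{thm}\label{main}
Let $X$ be a $(\Delta,0)$-process from $(t,x)$ in $H$, let $0<\ell\le T-t$, and let $p=1+2e^{2\Delta+2}$. The measures \eqref{occ} satisfy $\Ent(\nu|\mu)\le\Delta$. For every Borel set $\Gamma\subset[0,1]\times H$,
$$
\big(\mu(\Gamma)/2\big)^p\le\nu(\Gamma)\le2\,\mu(\Gamma)^{1/p}.
$$
\end{thm}

\begin{proof}
It suffices to prove \eqref{ent} for bounded Borel $f$, and \eqref{two} for Borel $0\le f\le1$. By approximation $(\mu+\nu)$-almost everywhere, we may take $f$ regular and depending on $s$ and on $d$ coordinates only.

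The projection of $X$ on $e_1,\dots,e_d$ is a $(\Delta,0)$-process in $\R^d$, because $\cA_\Delta$ is stable under compression. The rescaled process $\ell^{-1/2}X_{t+\ell\,\cdot}$ is of the same type, with $\ell A$ in place of $A$. So we may assume that $H=\R^d$, $t=0$, $\ell=1$, and $dX=AX\,dr+\sqrt{a_r}\,dB$.

We may also assume that $a$ has continuous paths. Indeed, set $a_r=I$ for $r<0$. The averages $h^{-1}\int_{r-h}^ra_v\,dv$ stay in $\cA_\Delta$, and the corresponding processes converge to $X$ in mean square.

We now use a smoothed version of Gy\"ongy's mimicking argument \cite{Gy}. Let $\zeta$ be independent of everything else, with density proportional to $\exp(-\sqrt{1+|z|^2})$. Put $X^\ep_r=X_r+\ep e^{rA}\zeta$, and let $\kappa_r$ be the density of $\ep e^{rA}\zeta$. Every derivative of $\kappa_r$ is bounded by a constant times $\kappa_r$. Hence
$$
\bar a(s,z)=\frac{\E\big[a_{s^2}\,\kappa_{s^2}(z-X_{s^2})\big]}{\E\big[\kappa_{s^2}(z-X_{s^2})\big]}
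$$
is regular. It takes its values in $\cA_\Delta$, and $\bar a(s,X^\ep_{s^2})=\E[a_{s^2}\,|\,X^\ep_{s^2}]$.

Let $\cL$ be the operator built from $\bar a$. Let $\nu^z$ and $\mu^z$ be the measures \eqref{occ} for the corresponding diffusion started at $z$. They satisfy \eqref{ent} and \eqref{two}, since the translation by $e^{s^2A}z$ reduces to the case $z=0$. Let $v$ be the test function with $\cL v=-f$. We apply It\^o's formula to $v(s,X^\ep_{s^2})$ and condition on $X^\ep_{s^2}$ in the second order term. This gives
$$
\E\int_0^1f(s,X^\ep_{s^2})\,ds=\E\,v(0,x+\ep\zeta)=\E\,\nu^{x+\ep\zeta}(f).
$$
By Jensen's inequality, \eqref{ent} and \eqref{two} hold for the pair $\E\,\nu^{x+\ep\zeta}$, $\E\,\mu^{x+\ep\zeta}$. We conclude by letting $\ep\to0$.
\end{proof}

\begin{rem}
(i) Integrating the upper bound over the level sets of $f$ gives Krylov's estimate in its usual form: $\nu(|f|)\le C_{p,q}\|f\|_{L^q(\mu)}$ for every $q>p$.

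(ii) The exponent must grow exponentially in $\Delta$. Take $H=\R$, $A=0$, $x=0$, $\ell=1$, and a constant $a<1$ with $\varphi(a)=\Delta$. The sets $\{|z|>Rs\}$, with $R\to\infty$, force $p\ge1/a\ge e^\Delta$. In the same example $\Ent(\nu|\mu)=\Delta/2$.

(iii) The bound on $|e^{rA}|_2$ is needed only to make $X$ an $H$-valued process. The same proof applies to the coordinate process in $\R^{\mathbf N}$, for arbitrary $\lambda_k\ge0$. This covers the Wiener space case $A=0$.
\end{rem}

\begin{cor}\label{overlap}
There is $c_0=c_0(\Delta,N)\in(0,1)$ with the following property. Let $X$ and $X'$ be $(\Delta,N)$-processes from $(t,x)$ and $(t,x')$, and let $0<\ell\le T-t$ with $|x-x'|^2\le\ell$. Then their measures \eqref{occ} satisfy $\|\nu-\nu'\|\le1-c_0$.
\end{cor}

\begin{proof}
The stochastic exponential of $-\int\theta\,dW$ is a martingale. By the reverse H\"older inequality \cite[Theorem 3.1]{Kaz}, its terminal value has a moment of some order $q>1$ bounded by $C$, where $q$ and $C$ depend only on $N$. Under the probability with this density, $X$ is a $(\Delta,0)$-process. Theorem~\ref{main} and H\"older's inequality give
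$$
(\mu(\Gamma)/2)^p\le C^{1/q}\,\nu(\Gamma)^{1-1/q},
$$
and likewise for $X'$.

By \eqref{gausstv}, $\|\mu-\mu'\|\le\int_0^1\min(1,\frac1{2s})\,ds\le\frac78$. So for every $\Gamma$, one of $\mu(\Gamma^c)$ and $\mu'(\Gamma)$ is at least $1/16$. Hence $\nu(\Gamma^c)+\nu'(\Gamma)\ge c_0$.
\end{proof}

In $\R^d$ one would now iterate on nested cylinders. This is not possible here, since the process leaves every ball of radius $C\sqrt\ell$ in a time much shorter than $\ell$. We use the following interpolation inequality instead.

\begin{lemme}\label{interp}
Let $n,n'$ be probability measures on $H$ with finite first moments. Let $\alpha\in(0,1)$ and $\ep\ge0$. If $f$ is bounded, Borel, and $|f(z)-f(z')|\le S(|z-z'|+\ep)^\alpha$, then
$$
|n(f)-n'(f)|\le S\,\|n-n'\|^{1-\alpha}\big(\cW(n,n')+\ep\big)^\alpha .
$$
\end{lemme}

\begin{proof}
Suppose $\tau=\|n-n'\|>0$, and write $n-n'=\tau(n_1-n_2)$ with probability measures $n_1,n_2$. By the Kantorovich--Rubinstein duality, $\cW(n_1,n_2)=\cW(n,n')/\tau$. An optimal coupling of $n_1$ and $n_2$, together with Jensen's inequality, bounds the left side by $\tau S(\cW(n,n')/\tau+\ep)^\alpha$.
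\end{proof}

\begin{thm}\label{holder}
There are $\alpha\in(0,1)$ and $C$, depending only on $\Delta$ and $N$, for which the following holds. Let $u:[0,T]\times H\to\R$ be bounded and Borel, and let $L_0,L_1\ge0$ and $\alpha_0\in[0,\alpha]$. Assume that:
\begin{description}
\item[(i)] $|u(T,x)-u(T,y)|\le L_0|x-y|^{\alpha_0}$ for $x\ne y$;
\item[(ii)] for every $(t,x)$ and $\kappa>0$, there are $(\Delta,N)$-processes $X^+$ and $X^-$ from $(t,x)$ with
$$
\pm\big(u(t,x)-\E\,u(r,X^\pm_r)\big)\le L_1\sqrt{r-t}+\kappa,\qquad t\le r\le T .
$$
\end{description}
Then, for $t<T$ and $x,y\in H$,
$$
|u(t,x)-u(t,y)|\le C\big(L_0+L_1T^{(1-\alpha_0)/2}\big)\,(T-t)^{(\alpha_0-\alpha)/2}\,|x-y|^\alpha .
$$
\end{thm}

\begin{proof}
With $K$ as in \eqref{W1}, choose $\alpha$ so small that $(1-c_0)^{1-\alpha}(2+4K)^\alpha\le1-c_0/2$. Put $L_2=L_0+L_1T^{(1-\alpha_0)/2}$ and $\omega(t)=(T-t)^{(\alpha_0-\alpha)/2}$. For $\ep>0$, the quantity
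$$
S=\sup_{t<T,\;x,y\in H}\ \frac{u(t,x)-u(t,y)}{\omega(t)\,(|x-y|+\ep)^\alpha}
$$
is finite, because $u$ is bounded.

Fix $t,x,y$, and put $\delta=|x-y|+\ep$. Let $n_r$ be the law of $X^+_r$ started from $(t,x)$, and $n'_r$ the law of $X^-_r$ started from $(t,y)$. By (ii) and \eqref{W1},
\begin{gather}
u(t,x)-u(t,y)\le(n_r-n_r')\big(u(r,\cdot)\big)+2L_1\sqrt{r-t}+2\kappa,\label{step}\\
\cW(n_r,n_r')\le|x-y|+2K\sqrt{r-t}.\nonumber
\end{gather}
The bounds below do not depend on the processes, so $\kappa$ can be sent to $0$.

If $2\delta^2>T-t$, take $r=T$. Then (i) gives
$$
u(t,x)-u(t,y)\le CL_2\delta^{\alpha_0}\le2CL_2\,\omega(t)\,\delta^\alpha .
$$

If $2\delta^2\le T-t$, take $\ell=\delta^2$ and $r=t+\ell s^2$ with $s\in[0,1]$. Then $\omega(r)\le2^\alpha\omega(t)$ and $\cW(n_r,n_r')+\ep\le(1+2K)\delta$. By Corollary~\ref{overlap},
$$
\int_0^1\|n_r-n_r'\|\,ds=\|\nu-\nu'\|\le1-c_0 .
$$
We integrate \eqref{step} in $s$, and use Lemma~\ref{interp} and Jensen's inequality:
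\begin{align*}
u(t,x)-u(t,y)&\le S\,\omega(t)\,(1-c_0)^{1-\alpha}(2+4K)^\alpha\delta^\alpha+2L_1\delta\\
&\le\big((1-c_0/2)S+2L_2\big)\,\omega(t)\,\delta^\alpha .
\end{align*}

The two cases give $S\le\max\{2CL_2,\,(1-c_0/2)S+2L_2\}$. So $S$ is at most a constant times $L_2$, uniformly in $\ep$. It remains to let $\ep\to0$.
\end{proof}

The function in \eqref{example} is a martingale along the corresponding diffusion. So Theorem~\ref{holder} becomes false if the Hilbert--Schmidt bound is replaced by a bound, however small, in a Schatten norm of index $q>2$.

\section{The forward-backward system}\label{sec4}

We return to \eqref{fb}, with $Y$ in $\R^m$ and $Z$ in $L_2(\Xi,\R^m)$. The filtration is now the augmented filtration of $W$. A solution is a predictable square integrable triple $(X,Y,Z)$ with $X$ and $Y$ continuous.

\begin{hyp}\label{hF}
The coefficients are measurable, and there are constants $\Delta$ and $L$ such that:
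\begin{description}
\item[(i)] $\sigma\sigma^*(t,x,y)\in\cA_\Delta$ and $|\sigma(t,x,y)-\sigma(t,x',y')|_2\le L(|x-x'|+|y-y'|)$;
\item[(ii)] $\Phi$ is bounded by $L$ and is $L$-Lipschitz;
\item[(iii)] $|b|+|\vartheta|+|F-z\vartheta|\le L(1+|y|+|z|)$ for some measurable $\Xi$-valued function $\vartheta(t,x,y,z)$;
\item[(iv)] for each $R$, the functions $b$ and $F$ are Lipschitz in $(x,y,z)$ on $\{|y|\le R,\ |z|\le R\}$, uniformly in $t$.
\end{description}
\end{hyp}

For $m=1$, every $F$ with $|F|\le C(1+|y|+|z|^2)$ has the form (iii): take $\vartheta=Fz^*/(1+|y|+|z|^2)$. For systems, (iii) is a structure condition of the type used in \cite{LSU}.

For an example, let $A$ be the Dirichlet Laplacian in $L^2(0,1)$. Let $U(x,y)$ be the integral operator with kernel $k(x(\xi),x(\xi'),y)$, where $k$ is bounded and Lipschitz. Then $\sigma=I+UU^*$ satisfies (i).

We need two facts about the equation
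\begin{equation}\label{free}
dX_r=AX_r\,dr+\varsigma(r,X_r)\,dW_r,\qquad\varsigma\varsigma^*\in\cA_\Delta,\qquad|\varsigma(r,x)-\varsigma(r,y)|_2\le\kappa|x-y| .
\end{equation}
Its solution is a Markov process, and we write $\Pi_{t,r}(x)$ for its transition probabilities. The first fact is the gradient estimate of \cite{PZ}, with the dependence on $\kappa$ made explicit. We prove it by a coupling in the style of \cite{Wa}.

\begin{lemme}\label{bismut}
If $0<r-t\le\kappa^{-2}$, then
$$
\cW\big(\Pi_{t,r}(x),\Pi_{t,r}(y)\big)\le2|x-y|,\qquad\|\Pi_{t,r}(x)-\Pi_{t,r}(y)\|\le C_\Delta\frac{|x-y|}{\sqrt{r-t}} .
$$
\end{lemme}

\begin{proof}
The first bound follows from Gronwall's lemma. For the second, let $X$ start from $(t,x)$, and put $\phi_v=(r-v)/(r-t)$. On $[t,r]$, solve
$$
d\eta=A\eta\,dv+\phi^{-1}\big[\varsigma(v,X+\phi\eta)-\varsigma(v,X)\big]\,dW,\qquad\eta_t=y-x .
$$
The coefficient is $\kappa$-Lipschitz in $\eta$ and vanishes at $\eta=0$, so $\E|\eta_v|^2\le e|x-y|^2$. The process $X'=X+\phi\eta$ satisfies $X'_t=y$ and $X'_r=X_r$. It solves \eqref{free} with the additional drift $-\eta/(r-t)$. By \eqref{facts}, this drift equals $\varsigma(v,X')k_v$ for some $k$ with $|k_v|^2\le e^{1+\Delta}|\eta_v|^2/(r-t)^2$.

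Switch off the drift when $\int|k|^2$ reaches $n$, apply Girsanov's theorem and Pinsker's inequality, and let $n\to\infty$. This gives $\|\Pi_{t,r}(x)-\Pi_{t,r}(y)\|^2\le\frac14\E\int_t^r|k_v|^2dv$.
\end{proof}

A Lipschitz map from $H$ to $\R^m$ is G\^ateaux differentiable almost everywhere for every nondegenerate Gaussian measure \cite{Ph}. We write $\nabla u$ for the G\^ateaux derivative in $x$ where it exists, and put $\nabla u=0$ elsewhere. Theorem~\ref{main} allows us to identify $Z$ with this gradient.

\begin{lemme}\label{ident}
Let $u:[t,T]\times H\to\R^m$ be bounded, continuous, and Lipschitz in $x$ uniformly in time. Let $X$ solve \eqref{free} from $(t,x)$, on any stochastic basis. Then $u(r,\cdot)$ is G\^ateaux differentiable at $X_r$ for $dr\otimes\p$-almost every $(r,\omega)$. Suppose moreover that
$$
du(r,X_r)=-\psi_r\,dr+Z_r\,dW_r,\qquad\E\int_t^T\big(|\psi_r|^2+|Z_r|^2\big)\,dr<\infty .
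$$
Then $Z_r=\nabla u(r,X_r)\,\varsigma(r,X_r)$ almost everywhere.
\end{lemme}

\begin{proof}
The first claim holds because $\nu\ll\mu$. For the second, fix $k\in\Xi$, $h>0$ and $r\in(t+h,T]$. Put $w=(W_r-W_{r-h})k$. Let $X^\ep$ solve \eqref{free} on $[r-h,r]$, starting from $X_{r-h}$, with the additional drift $\ep\,\varsigma(v,X^\ep_v)k$. Girsanov's theorem gives
$$
\E_{r-h}\,u(r,X_r^\ep)=\E_{r-h}\big[e^{\ep w-\ep^2h|k|^2/2}\,u(r,X_r)\big].
$$
By Gronwall's lemma, $X^\ep_v-X_v=O(\ep h)$ in $L^2$. Hence, again in $L^2$,
$$
X^\ep_r-X_r=\ep\,\xi_{r,h}+O(\ep h^{3/2}),\qquad\xi_{r,h}=\int_{r-h}^re^{(r-v)A}\varsigma(v,X_v)k\,dv .
$$
Divide by $\ep$ and let $\ep\to0$. For almost every $r$ we obtain, in $L^1$,
$$
\E_{r-h}\big[w\,u(r,X_r)\big]=\E_{r-h}\big[\nabla u(r,X_r)\,\xi_{r,h}\big]+O(h^{3/2}).
$$
The left side equals $\E_{r-h}\int_{r-h}^rZ_vk\,dv$, up to a term whose $L^1$ norm is at most $h|k|(\E\int_{r-h}^r|\psi_v|^2dv)^{1/2}$. Now divide by $h$ and let $h\to0$. In $L^1(dr\otimes\p)$, the two sides converge to the predictable processes $Z_rk$ and $\nabla u(r,X_r)\varsigma(r,X_r)k$.
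\end{proof}

For $R>0$, let $b_R$ and $F_R$ be obtained by projecting $y$ and $z$ on the balls of radius $R$. These functions are bounded and globally Lipschitz. They satisfy (iii) with the same $L$ and a bounded $\vartheta_R$, namely $\min(1,R/|z|)$ times $\vartheta$ at the projected point. We call \eqref{fb} with these coefficients the \emph{truncated system}.

\begin{df}
A \emph{field} on $[t_0,T]$ is a bounded continuous function $u:[t_0,T]\times H\to\R^m$ such that $\sup_t\Lip u(t,\cdot)<\infty$, and such that from every $(t,x)\in[t_0,T]\times H$ the truncated system has a solution with $Y_r=u(r,X_r)$.
\end{df}

\begin{prop}\label{apriori}
There is $C_*$, depending only on $\Delta,L,T,m$, such that every field $u$ and the associated solutions satisfy
$$
\|u\|_\infty\le C_*,\qquad\Lambda:=\sup_t\Lip u(t,\cdot)\le C_*,\qquad|Z|\le C_* .
$$
\end{prop}

\begin{proof}
Below, $C$ depends only on $\Delta,L,T,m$. The coefficient $\varsigma(r,x)=\sigma(r,x,u(r,x))$ satisfies the conditions in \eqref{free}, with $\kappa=L(1+\Lambda)$. Along a solution we can write $b_R=\varsigma\,\theta^0$, where $\theta^0=\varsigma^*(\varsigma\varsigma^*)^{-1}b_R$ is bounded.

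\emph{(a) Bound on $Z$.} Remove the drift $b_R$ by Girsanov's theorem. Then $X$ solves \eqref{free}, and $Y$ has the generator $F_R+Z\theta^0$. As $Y$ is bounded, $Z$ is square integrable for the new probability. Lemma~\ref{ident} gives $|Z|\le C\Lambda$.

\emph{(b) H\"older estimate.} Let $\mathbb Q$ be the probability under which $W^{\mathbb Q}=W-\int\vartheta_R\,dr$ is a Wiener process. With $F^0=F_R-Z\vartheta_R$ and $\theta=\theta^0+\vartheta_R$, we have
$$
dX=AX\,dr+\varsigma\,(\theta\,dr+dW^{\mathbb Q}),\qquad dY=-F^0dr+Z\,dW^{\mathbb Q},\qquad|F^0|+|\theta|\le C(1+|Y|+|Z|).
$$
It\^o's formula for $e^{Cr}|Y_r|^2$ gives $|Y_\tau|^2+\E^{\mathbb Q}_\tau\int_\tau^T|Z_r|^2dr\le C$ for every stopping time $\tau$. Hence $\|u\|_\infty\le C$. Moreover, under $\mathbb Q$ the process $X$ is a $(\Delta,N)$-process with $N\le C$, and
$$
|u(t,x)-\E^{\mathbb Q}u(r,X_r)|\le\E^{\mathbb Q}\int_t^r|F^0|\,dv\le C\sqrt{r-t}.
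$$
We apply Theorem~\ref{holder} on $[t_0,T]$ to each component of $u$, with $\alpha_0=\alpha$. This yields
\begin{equation}\label{hu}
|u(t,x)-u(t,y)|\le C|x-y|^\alpha ,
\end{equation}
where $C$ and $\alpha$ do not depend on $R$, $t_0$ or $\Lambda$.

\emph{(c) Lipschitz estimate.} By (a) and (b), $|b_R|\le C(1+\Lambda)$ and $|F_R|\le C(1+\Lambda)^2$ along solutions. Let $\kappa^2h\le1$. Over a time $h$, the process $X$ stays within $C(1+\Lambda)h$, in $L^2$, of the solution of \eqref{free} with the same starting point. Therefore the functions
$$
e_r=u(r,\cdot)-\Pi_{r,r+h}\,u(r+h,\cdot)
$$
are bounded by $C(1+\Lambda)^2h$. Let $\ell\le T-t$ with $\kappa^2\ell\le1$, and take $h=\ell/n$. Then
$$
u(t,\cdot)=\Pi_{t,t+\ell}\,u(t+\ell,\cdot)+\sum_{i=0}^{n-1}\Pi_{t,t+ih}\,e_{t+ih}.
$$
By Lemma~\ref{bismut}, the values of the sum at $x$ and at $y$ differ by at most $C(1+\Lambda)^2(h+\sqrt\ell\,|x-y|)$. We let $n\to\infty$.

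By \eqref{hu} and Lemmas~\ref{interp} and~\ref{bismut}, the first term has Lipschitz constant at most $C\ell^{(\alpha-1)/2}$. If $\ell=T-t$, its Lipschitz constant is also at most $2L$. Now take any $\ell\le1$ with $\kappa^2\ell\le1$, and use these bounds with $\min(\ell,T-t)$ in place of $\ell$. We obtain, for a constant $C_1\ge\max(1,L)$,
$$
\Lambda\le C_1\ell^{(\alpha-1)/2}+C_1(1+\Lambda)^2\sqrt\ell .
$$
The choice $\sqrt\ell=1/(2C_1(1+\Lambda))$ gives $\Lambda\le C(1+\Lambda)^{1-\alpha}+(1+\Lambda)/2$. Hence $\Lambda\le C$.
\end{proof}

\begin{thm}\label{fbsde}
Let Assumptions \ref{hA} and \ref{hF} hold. For every $(t,x)\in[0,T]\times H$, the system \eqref{fb} has exactly one solution $(X^{t,x},Y^{t,x},Z^{t,x})$ such that $Y^{t,x}$ and $Z^{t,x}$ are bounded. The function $u(t,x)=Y^{t,x}_t$ is deterministic and continuous, and $Y_r^{t,x}=u(r,X_r^{t,x})$. It is bounded and Lipschitz in $x$, with constants depending only on $\Delta,L,T,m$.
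\end{thm}

\begin{proof}
We follow the continuation method of \cite{De}. We may assume $C_*\ge L$. Fix $R\ge C_*$.

Consider the truncated system on an interval $[t,t']$ of length at most $h$. We allow a square integrable initial value, and any bounded $C_*$-Lipschitz terminal function. Given $(Y,Z)$, solve the forward equation for $X$, and then the Lipschitz backward equation for a new pair $(Y',Z')$. Put $\|(Y,Z)\|^2=\sup_r\E|Y_r|^2+\E\int|Z_r|^2dr$. For the differences produced by two inputs, the usual estimates read
$$
\sup_r\E|\delta X_r|^2\le C_R\big(\E|\delta X_t|^2+h\|(\delta Y,\delta Z)\|^2\big),\qquad\|(\delta Y',\delta Z')\|^2\le C_R\sup_r\E|\delta X_r|^2 .
$$
So for $h\le h_R$ there is a unique solution, and it is Lipschitz with respect to the initial value.

If $X_t=x$, the solution depends only on the increments of $W$ after time $t$, so $Y_t=u(t,x)$ is deterministic. Approximating by simple random variables gives $Y_t=u(t,X_t)$ for random initial values. By uniqueness, $Y_r=u(r,X_r)$ for all $r$. The function $u$ is bounded, and Lipschitz in $x$. It is continuous in time, because
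$$
|u(t,x)-u(r,x)|\le\|F_R\|_\infty(r-t)+\Lip u(r,\cdot)\,\E|X_r-x| .
$$

We thus have a field on $[T-h_R,T]$, and it is $C_*$-Lipschitz by Proposition~\ref{apriori}. We repeat the construction on the preceding interval, with terminal function $u(T-h_R,\cdot)$, and concatenate the solutions. After finitely many steps we obtain a field on $[0,T]$. The associated solutions satisfy $|Y|\le R$ and $|Z|\le R$, so they solve \eqref{fb}.

Two solutions with bounded $(Y,Z)$ solve the same truncated system, if $R$ is large enough. Going backward through the intervals, local uniqueness shows that both satisfy $Y_r=u(r,X_r)$. Going forward, it shows that they coincide.
\end{proof}

\section{Application to nonlinear PDEs}\label{sec5}

We now solve \eqref{pde}, for $u$ with values in $\R^m$. We take $b=0$. First order terms can be put in $F$, since $\sigma$ has a bounded right inverse. We adapt the notion of mild solution of \cite{FT,BC} by freezing $u$ in the second order term.

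\begin{df}
Let $u:[0,T]\times H\to\R^m$ be bounded, continuous, and Lipschitz in $x$ uniformly in $t$. Let $\Pi^u$ be the transition function of \eqref{free} for $\varsigma(r,x)=\sigma(r,x,u(r,x))$. We call $u$ a \emph{mild solution} of \eqref{pde} if, for all $(t,x)$,
\begin{equation}\label{mild}
u(t,x)=\Pi^u_{t,T}\Phi(x)+\int_t^T\Pi^u_{t,r}\Big[F\big(r,\cdot,u(r,\cdot),\nabla u(r,\cdot)\,\varsigma(r,\cdot)\big)\Big](x)\,dr .
\end{equation}
\end{df}

By Lemma~\ref{ident}, the value given to $\nabla u$ at points of non-differentiability does not affect \eqref{mild}.

\begin{thm}\label{kolm}
Let Assumptions \ref{hA} and \ref{hF} hold, with $b=0$. Equation \eqref{pde} has a unique mild solution, namely $u(t,x)=Y^{t,x}_t$. Moreover, almost everywhere,
$$
Z_r^{t,x}=\nabla u(r,X_r^{t,x})\,\sigma(r,X_r^{t,x},Y_r^{t,x}).
$$
\end{thm}

\begin{proof}
\emph{(a) Existence.} Let $u$ be given by Theorem~\ref{fbsde}. Then $X^{t,x}$ solves \eqref{free}, and Lemma~\ref{ident} gives the formula for $Z^{t,x}$. Taking expectations in the backward equation gives \eqref{mild}.

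\emph{(b) Uniqueness.} Let $u$ be a mild solution, and let $X$ solve \eqref{free} from $(t,x)$. The function $\psi=F(\cdot,\cdot,u,\nabla u\,\varsigma)$ is bounded. By \eqref{mild} and the Markov property, $u(r,X_r)+\int_t^r\psi(v,X_v)\,dv$ is a bounded martingale. It therefore equals $u(t,x)+\int_t^rZ_v\,dW_v$ for some square integrable $Z$. By Lemma~\ref{ident}, $Z_r=\nabla u(r,X_r)\,\varsigma(r,X_r)$, which is bounded. So $(X,u(\cdot,X),Z)$ is the solution given by Theorem~\ref{fbsde}, and $u(t,x)=Y_t^{t,x}$.
\end{proof}

For linear equations, Theorem~\ref{holder} gives the strong Feller property with no continuity of the coefficients.

\begin{cor}
Let $b(t,x)$ be bounded and measurable, and let $\sigma(t,x)$ be measurable with $\sigma\sigma^*\in\cA_\Delta$. Let $\Pi_{t,r}(x)$ be a jointly measurable Markov transition function. Assume that for each $(t,x)$, the measures $\Pi_{t,r}(x)$ are the marginals of a weak solution of $dX=(AX+b)\,dr+\sigma\,dW$ started from $(t,x)$. Then
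$$
\|\Pi_{t,T}(x)-\Pi_{t,T}(y)\|\le C\Big(\frac{|x-y|}{\sqrt{T-t}}\Big)^\alpha ,
$$
where $C$ and $\alpha>0$ depend only on $\Delta$ and $\|b\|_\infty\sqrt T$.
\end{cor}

\begin{proof}
By \eqref{facts}, the weak solutions are $(\Delta,N)$-processes with $N^2=e^{1+\Delta}\|b\|_\infty^2T$. Apply Theorem~\ref{holder} to $u(t,x)=\Pi_{t,T}\ind_\Gamma(x)$, with $\alpha_0=L_1=0$ and $L_0=1$.
\end{proof}

\begin{rem}
Theorem~\ref{holder} also covers fully nonlinear Bellman equations. Consider a minimization problem with bounded measurable costs and bounded drift, in which the controlled covariance stays in $\cA_\Delta$. Suppose that the value function is Borel and obeys the dynamic programming principle. Then (ii) holds, with any control for $X^+$ and a $\kappa$-optimal control for $X^-$. So the value function is H\"older continuous in $x$ for $t<T$.
\end{rem}

\begin{rem}
The results have limits. We assume that $A$ is self-adjoint and that the noise is nondegenerate, which the semilinear theory of \cite{BC} does not require. The Hilbert--Schmidt condition excludes white noise multiplied pointwise by a nonconstant function of the solution. The example \eqref{example} shows that any extension to that case must use more than bounds on the coefficient. We make no claim of uniqueness in law for measurable $\sigma$.
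\end{rem}

\end{document}
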